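\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{mainthm}{Theorem~\ref{main}}
\newtheorem*{expthm}{Theorem~\ref{expanders}}
\newtheorem*{timecor}{Corollary~\ref{time}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\renewcommand{\preceq}{\preccurlyeq}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\Run}{Run}
\DeclareMathOperator{\Eq}{Eq}
\DeclareMathOperator{\Is}{Is}

\begin{document}

\title{Expanders in groups with quadratic Dehn function}
\author{Claude}
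\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely presented group with quadratic Dehn function that
contains expanders. It comes from a general Higman embedding theorem, which
also shows that every finitely generated group with word problem in
nondeterministic linear time is an undistorted subgroup of a group with
quadratic Dehn function.
\end{abstract}

\maketitle

\section{Introduction}

A finitely presented group has \emph{quadratic Dehn function} if loops of
length $n$ in its Cayley complex can be filled with about $n^2$ cells, and in
general with no fewer. Non-hyperbolic CAT(0) groups and automatic groups have
this property, and it is often regarded as a weak form of non-positive
curvature. We ask what it implies about subgroups and coarse geometry.

Examples have been found one family at a time. Dison, Elder, Riley, and Young
\cite{DERY} proved that Stallings' group has quadratic Dehn function, and
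Carter and Forester \cite{CF} proved this for all finitely presented
Stallings--Bieri groups. The class includes $\SL_n(\Z)$ for $n\geq 5$
\cite{Young}, groups containing solvable Baumslag--Solitar groups \cite{CT} or
free Burnside groups \cite{W1}, and groups with unsolvable conjugacy problem
\cite{OS}. We show that it also includes the following.

\begin{expthm}
There is a finitely presented group with quadratic Dehn function whose Cayley
graph contains a sequence of expanders, embedded with uniform bi-Lipschitz
constants. This group has no coarse embedding in Hilbert space, is not exact,
and does not satisfy the Baum--Connes conjecture with coefficients.
\end{expthm}

Groups containing expanders in a weak sense are due to Gromov
\cite{Gromov2,AD}, and groups containing them isometrically to Osajda
\cite{Osajda}. Both constructions are probabilistic. Finitely presented
examples are obtained from them through Higman's theorem \cite{Higman} or its
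refinement by Sapir \cite{Sapir}. We know of no earlier example with even a
polynomial Dehn function.

Two things are needed. One is a group containing expanders whose relators are
easy to recognize, and we give an explicit one. The other is a version of
Higman's theorem that reaches the quadratic level. Following Wagner \cite{W2},
define the \emph{mass} of a null word $w$ in $\langle X\mid R\rangle$ to be the
least value of $\sum|r_i|^2$, over all ways of writing $w$ as a product of
conjugates of words $r_i^{\pm1}$ with $r_i\in R$. We call a language
\emph{splittable} if membership can be certified in linear time, or more
generally by a recursion that makes $a$ calls on inputs $b$ times shorter, with
$a<b^2$; see Definition \ref{splittable}.

\begin{mainthm}
Let $G=\langle X\mid R\rangle$ with $X$ finite and $R$ splittable. Suppose that
null words of length $n$ have mass at most $f(n)$, where $f(n)/n^2\geq 1$ is
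non-decreasing. Then $G$ is an undistorted subgroup of a finitely presented
group with Dehn function $\preceq f$.
\end{mainthm}

\begin{timecor}
If the word problem of a finitely generated group $G$ is solvable in
nondeterministic time $T$, where $T(n)\geq n$ is superadditive, then $G$ is an
undistorted subgroup of a finitely presented group with Dehn function
$\preceq T(n)^2$.
\end{timecor}

The first bound of this kind, $n^2T(n^2)^4$, is due to Birget, Olshanskii,
Rips, and Sapir \cite{BORS}. Chornomaz and Wagner \cite{CW} lowered it to
$n^2T(n^2)^{2+\eps}$ and conjectured $T(n)^{2+\eps}$. Wagner \cite{W2} proved
$n^4+T(n)^{2+\eps}$ and announced a further improvement, noting that it would
not give quadratic Dehn functions in general. The exponent $2$ in the corollary
cannot be lowered, as $G=\Z^2$ shows. We also obtain a group with quadratic
Dehn function containing Grigorchuk's group of intermediate growth (Corollary
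\ref{examples}).

\subsection*{Methods}
Our expanders are congruence quotients of a free group of integer matrices, as
in Margulis' graphs of large girth \cite{Margulis1}. We realize them as finite
orbits on a torus and label each edge by the integer vector carried when
reducing modulo $1$. Hyperbolicity of the action lets us recover a vertex from
the labels along a path. An affine coordinate, modeled on the invariant that
Margulis used to construct proper affine actions \cite{Margulis2}, tells us
which graph the path is in.

The embedding theorem does not use $S$--machines. We first embed $G$ in a group
with finitely many \emph{families} of generators and relators, each indexed by
a homogeneous space of a product of free groups. Each family is a single orbit,
but the symmetries of different families do not fit together. We adjoin them
separately and reconcile them inside direct products, much as the infinitely
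many relations of the Stallings--Bieri group $SB_2$ follow from commutation in
$F_2\times F_2$. As in \cite{CF,CT,Young}, Gromov's subdivision argument
\cite[5.A$_3''$]{Gromov1} reduces the area estimate to triangles. These are cut
along trees into pieces that are either thin or small.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Dehn functions}
Let $H$ be a finitely presented group with word metric $d$. A \emph{path} is an
edge path in its Cayley graph, and the \emph{area} of a loop is the least
number of relators needed to fill it. We write $f\preceq g$ if
$f(n)\leq Cg(Cn+C)+Cn+C$ for some $C$.

A path from $x$ to $y$ is \emph{short} if its length is $O(d(x,y))$. Implied
constants depend only on the groups and machines under discussion. If a
subgroup $A$ is generated by a specified set of generators of $H$, an
\emph{$A$--path} is a path labelled by them. So $A$ is undistorted when any two
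points of a left coset of $A$ are joined by a short $A$--path.

Throughout, $f$ is a function on the positive reals such that $f(n)/n^2\geq1$
is non-decreasing, and $f(0)=0$. Then $f(m)+f(n)\leq f(m+n)$,
$f(n/2)\leq f(n)/4$, and $Cf(n)\leq f(Cn)$ for $C\geq1$. We use Gromov's
argument in the following form.

\begin{lemma}\label{gromov}
Let $\mathcal N$ be a family of paths with endpoints in $\Omega\subset H$,
closed under reversal, such that any two points of $\Omega$ are joined by a
short member. If every loop of length $n$ made of three members has area
$f(O(n))$, then so does every loop of length $n$ made of any number of members.
\end{lemma}

\begin{proof}
Fix a short member for each pair of points. Let $a(n)$ be the largest area
between a concatenation $p$ of members, of length at most $n$, and the fixed
member with the same ends. Write $p=p_1qp_2$, where $q$ is a member and
$p_1,p_2$ are concatenations of length at most $n/2$. The path $q$ and the
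fixed members for $p_1$, $p_2$, $p_1q$, $p$ form two triangles. Hence
$a(n)\leq 2a(n/2)+f(Cn)$, and so $a(n)\leq 2f(Cn)$.
\end{proof}

\subsection*{CAT(0) groups}
Suppose $A$ acts geometrically on a CAT(0) space, so that its Dehn function is
at most quadratic \cite[III.$\Gamma$.1.6]{BH}. A short $A$--path is
\emph{straight} if its orbit image, suitably parametrized, stays within a fixed
distance of the geodesic joining its ends. Any two points of $A$ are joined by
a straight path.

\begin{lemma}\label{thin}
Let $1\leq\ell=O(n)$. A quadrilateral of $A$--paths with two opposite sides
straight and of length at most $n$, and the other two of length at most
$\ell$, has area $O(\ell n)$.
\end{lemma}

\begin{proof}
By convexity of the metric, the straight sides stay $O(\ell)$ apart. Cut the
quadrilateral into $O(n/\ell)$ loops of length $O(\ell)$.
\end{proof}

\subsection*{Small cancellation}
We need two standard results. First, let a symmetrized set of relators in a
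free product satisfy $C'(\lambda)$ with $\lambda\leq1/6$, lengths being counted
in syllables. Then the factors embed in the quotient. Moreover, the normal form
of any non-trivial element of the kernel has a subword $s$ such that some
cyclically reduced relator has reduced form $st$ with $|t|<3\lambda|st|$. This
is Greendlinger's lemma \cite[V.9.3]{LS}.

Second, let $\Theta$ be a graph with finite components, whose edges are
oriented and labelled by a finite set $X$. Assume that edges with the same
label have different initial vertices and different terminal vertices. Let
$G(\Theta)$ be generated by $X$, with the labels of closed paths as relators. A
\emph{piece} is a non-backtracking path whose label can also be read from
another vertex. Suppose every piece is shorter than $1/12$ of the girth of its
component. Then each component embeds isometrically in the Cayley graph of
$G(\Theta)$, and each null word $w$ is a product of conjugates of labels $r_i$
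of simple closed paths, with
\begin{equation}\label{linear}
\textstyle\sum|r_i|\ \leq\ 2|w|.
\end{equation}
See \cite{Ollivier,Gruber,GS}. The inequality is the usual one for
$C'(1/12)$ diagrams, applied to a diagram whose interior arcs are pieces.

\subsection*{Splittable languages}
All machines are nondeterministic and may have several tapes. Given languages
$L_1,\dots,L_k$ over a finite alphabet, a \emph{query} is a pair $(\tau,j)$. It
is \emph{true} if $\tau\in L_j$.

\begin{definition}\label{splittable}
The sequence $L_1,\dots,L_k$ is a \emph{splitting system} if for each $i$ there
are numbers $a\geq0$ and $b>1$ with $a<b^2$, and a linear time machine, such
that for all sufficiently long words $\sigma$:
\begin{enumerate}
\item Each computation on $\sigma$ rejects, or outputs boundedly many queries
$(\tau,j)$ with $j\leq i$. At most $a$ of them have $j=i$, and those satisfy
$|\tau|\leq|\sigma|/b$.
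\item $\sigma\in L_i$ if and only if some computation outputs a list of true
queries.
\end{enumerate}
A language is \emph{splittable} if it belongs to a splitting system.
\end{definition}

Using empty lists, we see that languages in nondeterministic linear time are
splittable. Here is a less trivial example. Let $L_1$ consist of the triples
$(p,q,pq)$ of integers, written with $n$, $n$, $2n$ binary digits for some $n$.
Assign a square integer matrix, of a fixed size, to each letter of a finite
alphabet. Let $L_2$ consist of the pairs $(w,M)$, where $M$ is the product
along $w$ and its entries are padded to $C|w|$ digits, for a large constant
$C$.

\begin{lemma}\label{arithmetic}
The languages $L_1,L_2$ form a splitting system.
\end{lemma}

\begin{proof}
Karatsuba's identity \cite{KO} reduces a product of $n$--digit numbers, by
additions and shifts, to three products of numbers with $n/2+O(1)$ digits.
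Guess their values, and take $a=3$, $b=1.9$. For $L_2$, guess the matrices of
the two halves of $w$ and check their product with boundedly many queries to
$L_1$.
\end{proof}

\section{The labelling lemma}\label{sec:label}

\subsection*{Two matrices}
Let $S$ consist of the matrices
\[
\begin{pmatrix}13&8\\8&5\end{pmatrix},\qquad
\begin{pmatrix}5&8\\8&13\end{pmatrix}
\]
and their inverses, acting on row vectors. Each $s\in S$ is symmetric, with
eigenvalues $\lambda^{\pm1}$ where $\lambda=9+4\sqrt5<18$. The four expanding
eigenlines make angles greater than $26^\circ$ with one another. Let $C_s$ be
the set of non-zero vectors within $10^\circ$ of the expanding eigenline of
$s$. Since $\lambda\sin10^\circ>2$ and $\lambda\tan10^\circ>1$, every non-zero
$\xi\notin C_{s^{-1}}$ satisfies
\begin{equation}\label{cones}
\xi s\in C_s\quad\text{and}\quad\|\xi s\|\geq2\|\xi\|.
\end{equation}
So the two matrices generate a free group. If $u,u'$ are reduced words of
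length $\ell$ with different first letters, then for every $\xi$,
\begin{equation}\label{expansive}
\max(\|\xi u\|,\|\xi u'\|)\ \geq\ 2^\ell\|\xi\|.
\end{equation}

\subsection*{The graphs}
Put $\beta_s=s-s^{-1}$ and $J=2000$. Let $V\cong\R^{8J+5}$ have as coordinates
$2\times2$ matrices $\xi_1,\eta_1,\dots,\xi_J,\eta_J,x$ and a number $\theta$.
Define an integral linear map $\rho(s)$ of $V$ by
\[
\xi_j\mapsto\xi_js,\qquad
\eta_j\mapsto\eta_js+\xi_js\beta_s,\qquad
x\mapsto s^{-1}xs+\theta\beta_s,\qquad
\theta\mapsto\theta .
\]
Then $\rho(s^{-1})=\rho(s)^{-1}$. Let $I\subset V$ be the cube in which all
entries lie in $[-1/3,2/3]$. Each point with dyadic rational entries has
exactly one integer translate in $I$.

Form a graph whose vertices are the dyadic points of $I$. For each vertex $z$
and each of the two displayed matrices $s$, there is a unique integer vector
$c$ with $z\rho(s)-c\in I$. Draw an edge from $z$ to this point and label it
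$(s,c)$. The set $X$ of labels that occur is finite. For $m=2,4,8,\dots$ let
$z_m$ be the vertex with
\[
\xi_j=2^{-jm}\,\mathrm{Id},\qquad\eta_j=0,\qquad x=0,\qquad\theta=1/m.
\]
Let $\Theta_m$ be its component, and $\Theta=\bigsqcup\Theta_m$.

\begin{lemma}[Labelling Lemma]\label{labelling}
The graphs $\Theta_m$ form a sequence of expanders. The graph $\Theta_m$ has
diameter $O(m)$ and girth at least $400m$, and every piece of $\Theta$ lying in
$\Theta_m$ has length at most $20m$.
\end{lemma}

\begin{proof}
Let $\hat s=s(1+\eps\beta_s)\in\SL_2(\Z[\eps])\subset\GL_4(\Z)$, where
$\eps^2=0$. If a word in the $\hat s$ has value $g+\eps g'$, then modulo $1$ it
takes $z_m$ to the point with $\xi_j=2^{-jm}g$, $\eta_j=2^{-jm}g'$, and
$x=g^{-1}g'/m$. As $m$ divides $2^{Jm}$, the graph $\Theta_m$ is the Cayley
graph of $\langle\hat s\rangle$ reduced modulo $2^{Jm}$.

The Zariski closure of $\langle\hat s\rangle$ lies in
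$\mathfrak{sl}_2\rtimes\SL_2$ and maps onto $\SL_2$. The kernel is an invariant
subspace, hence $0$ or $\mathfrak{sl}_2$, so the closure is connected and
perfect. Salehi Golsefidy \cite{SG} proved that for a finitely generated
subgroup of $\GL_k(\Z)$ with such a closure, the Cayley graphs of the
reductions modulo prime powers are expanders. In particular the diameter is
$O(\log|\Theta_m|)=O(m)$. A cycle of length $n$ gives a matrix
$g\neq\mathrm{Id}$ of norm at most $18^n$ that is congruent to $\mathrm{Id}$
modulo $2^{Jm}$. So $n\geq Jm/5=400m$.

Now take a piece of length $L$ in $\Theta_m$ and a second path with the same
label. Let $s_1\cdots s_L$ be the underlying reduced word in $S$, and let
$\delta_t\in V$ be the difference of the $t$-th vertices. The integer vectors
in the labels cancel, so
\[
\delta_t=\delta_{t-1}\rho(s_t).
\]
Each $\delta_t$ is non-zero and has entries in $[-1,1]$.

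Suppose both paths lie in $\Theta_m$, and let $\ell=\lfloor L/2\rfloor$. Write
their $\ell$-th vertices as $g+\eps g'$ and $h+\eps h'$. If $g\neq h$ modulo
$2^{Jm}$, take the least $j$ with $g\neq h$ modulo $2^{jm}$. The
$\xi_j$--coordinate of $\delta_\ell$ then has a row of norm at least $2^{-m}$.
Applying \eqref{expansive} forwards and backwards gives
$2^{\ell-m}\leq\sqrt2$, so $L\leq2m+1$. If $g=h$, all $\xi$--coordinates of
every $\delta_t$ vanish. The $\eta$--coordinates are then simply multiplied by
$s_t$ at each step, and the same argument applies to $g'\neq h'$.

Suppose instead that the second path lies in another component. Let $x_t$ and
$\theta$ be the last two coordinates of $\delta_t$, so that
$|\theta|\geq1/(2m)$. Choose vectors with $u_t=u_{t-1}s_t$ and
$v_t=v_{t-1}s_t$, such that $u_0\in C_{s_1}$ and $v_L\in C_{s_L^{-1}}$. By
\eqref{cones}, $u_t\in C_{s_t}$ and $v_{t-1}\in C_{s_t^{-1}}$ for
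$1\leq t\leq L$. Thus $u_t$ and $v_t$ always lie in different cones. Scale so
that $\det(u_t,v_t)=1$. Then $\|u_t\|\|v_t\|<1/\sin6^\circ<10$, and
$\omega_t=\det(u_tx_t,v_t)$ satisfies
\[
|\omega_t|\leq20,\qquad
\omega_t-\omega_{t-1}=\theta\det(u_t\beta_{s_t},v_t).
\]
Write $u_t=(u_+,u_-)$ and $v_t=(v_+,v_-)$ in a positively oriented orthonormal
eigenbasis of $s_t$, with the expanding direction first. The ratio
$r=u_-v_+/(u_+v_-)$ has $|r|\leq\tan10^\circ\cot16^\circ<0.62$, and so
\[
\det(u_t\beta_{s_t},v_t)=(\lambda-\lambda^{-1})\frac{1+r}{1-r}>4 .
\]
Hence $4L|\theta|\leq40$ and $L\leq20m$.
\end{proof}

\begin{lemma}\label{monster}
The group $G(\Theta)$ contains every $\Theta_m$ isometrically. It has a
presentation $\langle X\mid R\rangle$ with $R$ splittable, in which null words
of length $n$ have mass $O(n^2)$.
\end{lemma}

\begin{proof}
By Lemma \ref{labelling}, graphical small cancellation theory applies. Let $R$
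consist of the labels of closed paths of length at least $m$ based at $z_m$,
for all $m$. By the bounds on girth and diameter, the label of a simple closed
path is conjugate to a member of $R$ of comparable length. The bound on mass
follows from \eqref{linear}.

Each letter $(s,c)$ acts on $V$ by the integral affine bijection
$z\mapsto z\rho(s)-c$. Define $L_2$ using the matrices of these maps and their
inverses. For a non-empty word $w$, let $P(w)$ be the set of $z\in V$ whose
images under all prefixes of $w$, including the empty one, lie in $I$. Then $w$
can be read from a vertex $z$ if and only if $z\in P(w)$. The set $P(w)$ is a
compact convex polytope, defined by inequalities with coefficients of $O(|w|)$
digits. By Cramer's rule there is a constant $C$ such that its vertices, and
the points $z_m$ with $m\leq|w|$, have numerators and denominators of at most
$C|w|$ digits. Let $L_3$ consist of the pairs $(w,z)$ with $z\in P(w)$
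rational, these integers being padded to exactly $C|w|$ digits.

Put $q=\dim V+1$. Given $(w,z)$, cut $w$ into $2q$ nearly equal blocks $w_i$,
and guess the points $y_i=zw_1\cdots w_{i-1}$. Then $z\in P(w)$ if and only if
$y_i\in P(w_i)$ for all $i$. By Carath\'eodory's theorem, this holds if and
only if each $y_i$ is a convex combination of at most $q$ points $y$ with
$(w_i,y)\in L_3$. Taking these points affinely independent, the coefficients
have $O(|w|)$ digits. Guess the points and coefficients, and check the
arithmetic by boundedly many queries to $L_1$ and $L_2$. This shows that
$L_1,L_2,L_3$ is a splitting system, with $a=2q^2$ and $b=1.9q$ for $L_3$.

Finally, $w\in R$ if and only if $(w,z_m)\in L_3$ and $z_mw=z_m$ for some power
of two $m$ with $2\leq m\leq|w|$. So $R$ can be appended to the system.
\end{proof}

\section{The encoding lemma}\label{sec:encode}

\subsection*{Uniform presentations}
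Let $F$ be a non-trivial finitely generated free group and $\Gamma=F^N$, with
$N\geq3$. For $\gamma=(x_1,\dots,x_N)$ put $|\gamma|=\sum|x_i|$. The
\emph{standard subgroups} of $\Gamma$ are the trivial subgroup and the
subgroups
\[
\Sigma_k=\{x_1=x_2,\ \dots,\ x_{2k-1}=x_{2k}\}.
\]
The \emph{size} of a coset is the least length of an element in it. We identify
$\gamma\Sigma_k$ with $(x_1x_2^{-1},\dots,x_{2k-1}x_{2k}^{-1})\in F^k$. Its
size is the total length of this tuple.

\begin{definition}
A \emph{uniform presentation} is given by finitely many \emph{symbols} $r$,
each with a standard subgroup $\Sigma_r$, finitely many \emph{schemes}, and
finitely many \emph{extra relators}. It has a generator $r(\gamma)$ for each
symbol $r$ and each coset $\gamma\Sigma_r$. A scheme is an expression
\[
r_1(\pi_1\gamma)^{\pm1}\cdots r_m(\pi_m\gamma)^{\pm1},
\]
where the $\pi_i$ are permutations of the coordinates. It contributes one
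relator for each $\gamma\in\Gamma$. The extra relators are arbitrary words.
\end{definition}

The \emph{weight} of a generator is one more than the size of its coset, and
the weight of a word is the sum of the weights of its letters. The relator
given by a scheme at $\gamma$ \emph{costs} $(1+|\gamma|)^2$, and an extra
relator costs $1$. The cost of a null word is the least total cost of relators
needed to reduce it to the empty word.

\begin{lemma}[Encoding Lemma]\label{encoding}
Let $G=\langle X\mid R\rangle$ with $X$ finite and $R$ splittable, and suppose
that null words of length $n$ have mass at most $f(n)$. Then $G$ embeds in a
uniformly presented group $\Lambda$ in which null words of weight $n$ have cost
$f(O(n))$. An element of $G$ represented by a word of weight $n$ has length
$O(n)$ in $G$.
\end{lemma}

\subsection*{Programs}
Let $F$ be free on a finite alphabet $A$, which is to contain all letters used
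by the languages and machines below. Words of a language are regarded as
positive elements of $F$.

A \emph{program} is a finite set of \emph{clauses}
$\sigma\leftarrow\sigma_1,\dots,\sigma_m$ with $m\geq0$. Each $\sigma,\sigma_i$
has the form $P(\tau_1,\dots,\tau_k)$, where $P$ is a predicate symbol,
$k\geq1$, and the $\tau_j$ are group words in variables and letters of $A$. An
\emph{atom} is an expression $P(u_1,\dots,u_k)$ with $u_j\in F$; its weight is
$1+\sum|u_j|$. Atoms are \emph{derived} in the usual way, by substituting
elements of $F$ for the variables of a clause. If the last step of a derivation
substitutes values of total length $n$, the \emph{price} of the derivation is
\[
(1+n)^2+100\cdot(\text{sum of the prices of the derivations of the premises}).
\]
A program is \emph{quadratic} if every derivable atom of weight $n$ has a
derivation of price $O(n^2)$.

A \emph{fact} is a clause without premises or variables. A clause is
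\emph{normal} if it has a premise, and each of $\sigma,\sigma_i$ has the form
$P(x_{i_1}x_{i_2}^{-1},\dots,x_{i_{2k-1}}x_{i_{2k}}^{-1})$ with $2k$ distinct
variables.

\begin{lemma}\label{program}
For each splittable language $L$ there is a quadratic program, consisting of
facts and normal clauses, with a predicate $P_L$ such that $P_L(u)$ is
derivable if and only if $u\in L$.
\end{lemma}

\begin{proof}
At first we allow arbitrary clauses. Let $k=1000$. For $A'\subset A$, positive
words over $A'$ are defined by the facts $\Pos_{A'}(a)$ for
$a\in A'\cup\{1\}$, and the clause
\[
\Pos_{A'}(u_1\cdots u_k)\leftarrow\Pos_{A'}(u_1),\dots,\Pos_{A'}(u_k).
\]
Their prices satisfy $p(n)\leq100k\,p(\lceil n/k\rceil)+O(n^2)$. This gives
$p(n)=O(n^2)$ because $100k<k^2$.

A Turing machine can be simulated with linear slowdown by a machine with
several stacks. Write the stacks as a tuple of words, with tops on the left. A
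transition replaces $(q,az)$ by $(q',a'z)$, where $q,q'$ are states and $a,a'$
are tuples of words of length at most one. We include transitions that do
nothing. Fix a letter $\bullet$. For each transition, and for each sequence of
states $q_0,\dots,q_k$, take the clauses
\begin{align*}
\Run_{qq'}(\bullet,az,a'z)&\leftarrow\Pos_A(z),\\
\Run_{q_0q_k}(t^k,u_0z,u_kz)&\leftarrow\Pos_A(z),\
\Run_{q_{i-1}q_i}(t,u_{i-1},u_i)\quad(1\leq i\leq k),
\end{align*}
where $z$ and the $u_i$ are tuples, treated componentwise. Then
$\Run_{qq'}(t,u,v)$ is derivable exactly when $t=\bullet^{k^i}$ for some $i$
and the machine can pass from $(q,u)$ to $(q',v)$ in $k^i$ steps. In deriving
it, take $z$ to be the part of the stacks below depth $k^i$, which is never
reached. The stacks in the $\Run$ premises then have length at most $2k^i$. If
$p_i$ bounds the prices of these premises, then
$p_i\leq100k\,p_{i-1}+O(k^{2i})$, so $p_i=O(k^{2i})$. Hence all derivable
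$\Run$ atoms have quadratic price.

Now consider a splitting system over an alphabet $A'$, and assume that
predicates $P_j$ have been constructed for the languages $L_j$ with $j<i$.
Compose the machine for $L_i$ with itself $s$ times, deciding short words from
a table. This replaces $a,b$ by $a^s,b^s$, so we may assume that $100a<b^2$ and
that the machine is correct on all inputs. Arrange that it starts in state $q$
with $\sigma\$$ on one stack, and ends with $\tau_1\#\cdots\tau_m\#\$$ on that
stack, in a state $q'$ which records the indices $j_1,\dots,j_m$ of the
queries. Here $\#,\$\notin A'$, and the other stacks start and end empty. For
each such $q'$ take the clause
\[
P_i(\sigma)\leftarrow\Pos_{A'}(\sigma),\
\Run_{qq'}(t,\sigma\$,\tau_1\#\cdots\tau_m\#\$),\
P_{j_1}(\tau_1),\dots,P_{j_m}(\tau_m).
\]
By induction these clauses define $L_i$. The prices satisfy
$p(n)\leq100a\,p(n/b)+O(n^2)$, so they are $O(n^2)$.

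It remains to make the clauses normal. Add facts $\Is_a(a)$ for
$a\in A^{\pm1}\cup\{1\}$, and define equality by
\[
\Eq(x_1x_2^{-1},x_3x_4^{-1})\leftarrow\Is_1(x_1x_3^{-1}),\ \Is_1(x_2x_4^{-1}).
\]
In each old clause, write each variable as $xx'^{-1}$ with two fresh variables.
Write each argument as $s_1\cdots s_m$ with $m\geq1$, where each $s_i$ is an
old variable, its inverse, or an element of $A^{\pm1}\cup\{1\}$. Replace this
argument by $z_0z_m^{-1}$, with fresh variables $z_0,\dots,z_m$, and add the
premises $\Eq(z_{i-1}z_i^{-1},s_i)$ or $\Is_{s_i}(z_{i-1}z_i^{-1})$ as
appropriate. The old predicates keep their meaning. Setting every $x'$ and
$z_m$ to $1$ shows that prices increase by a bounded factor.
\end{proof}

\subsection*{Clauses as relators}
A relation expressing $h$ as a product of conjugates of $t$ makes $t=1$ imply
$h=1$. With enough conjugates it does not give the converse. This device is
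familiar from existentially closed groups \cite{HS}, and it is the source of
the factor $100$ above. As in Bennett's reversible simulation \cite{Bennett},
that overhead was absorbed by cutting into many pieces at once.

\begin{proof}[Proof of Lemma \textup{\ref{encoding}}]
Regard $R$ as a language over $X\sqcup\bar X\subset A$, where $\bar x$ stands
for $x^{-1}$, and take the program from Lemma \ref{program}. Let
$\phi\colon F\to G$ send $x$ to $x$, $\bar x$ to $x^{-1}$, and all other
letters to $1$. Choose $N$ large. The generators of $\Lambda$ are $t(\sigma)$
for atoms $\sigma$, $g(u)$ for $u\in F$, and the letters $y_i(\gamma)$ below.
The extra relators are $t(\sigma)$ for facts $\sigma$, $g(x)g(\bar x)$ for
$x\in X$, and $g(a)$ for $a\in A\setminus(X\cup\bar X)$. There is a scheme
\begin{equation}\label{mult}
g(x_1x_2^{-1})\,g(x_2x_3^{-1})=g(x_1x_3^{-1}).
\end{equation}
For each normal clause $\sigma\leftarrow\sigma_1,\dots,\sigma_m$ there is a
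scheme
\begin{equation}\label{implication}
h=\prod_{i=1}^{100m}y_i(\gamma)\,t(\sigma_i)\,y_i(\gamma)^{-1},
\end{equation}
where $h=t(\sigma)$ and the premises are repeated cyclically. There is one more
scheme of this form, with $h=g(x_1x_2^{-1})$ and the single premise
$P_R(x_1x_2^{-1})$. Each scheme has its own symbols $y_i$, whose standard
subgroup is trivial. So each $y$--letter occurs in only one relator.

Let $\Lambda_0$ be the free product of $G$ and the free group on the
underivable atoms. Let $\Lambda_1$ be the free product of $\Lambda_0$ and the
infinite cyclic groups generated by the $y$--letters. Interpret words in
$\Lambda_1$ by sending $g(u)$ to $\phi(u)$ and derivable atoms to $1$.

\emph{Claim. A word of weight $n$ that is trivial in $\Lambda_1$ is null in
$\Lambda$, with cost $f(O(n))$.}
If $\sigma$ is derivable, the cost of $t(\sigma)$ is at most the price of a
derivation. So all such letters can be deleted at cost $O(n^2)$. By
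\eqref{mult} and repeated halving, if $u$ is spelled by a word of length
$\ell$, then $g(u)$ can be exchanged for the corresponding word in the letters
$g(x)^{\pm1}$, $x\in X$, at cost $O(1+\ell^2)$. For $r\in R$ the atom $P_R(r)$
is derivable. Hence a non-empty relator $r$, written in the letters $g(x)$,
costs $O(|r|^2)$. A null word of $G$ of length $\ell$ therefore costs
$O(f(\ell))$. Now expand every $g(u)$ in the given word, and reduce it in the
free product by deleting trivial syllables. Each letter is deleted once, so the
claim follows from superadditivity of $f$.

By the claim, $\Lambda$ is the quotient of $\Lambda_1$ by the images of the
relators \eqref{implication}. If all premises are derivable, the image is
trivial. Otherwise it has the form
\[
h^{-1}y_1a_1y_1^{-1}\cdots y_ka_ky_k^{-1},\qquad k\geq100,
\]
after renumbering, where $h\in\Lambda_0$ and the $a_i\in\Lambda_0$ have
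infinite order. Any two cyclically consecutive syllables determine the relator,
its orientation, and their position in it. So pieces have at most three
syllables, and $C'(1/50)$ holds. In particular $\Lambda_0$ embeds in $\Lambda$.

Let $w$ be a word of weight $n$ that represents an element $v\in G$ and
contains a $y$--letter. If $w$ has a subword $w'=y^{\pm1}uy^{\mp1}$ with $u$
trivial in $\Lambda_1$, delete $w'$. Otherwise all $y$--letters of $w$ survive
in the normal form of $wv^{-1}\in\Lambda_1$. By Greendlinger's lemma, $w$ then
has a subword $w'$, beginning and ending with $y$--letters, which represents
all but at most $k/4$ syllables of a relator. If this relator is taken at
$\gamma$, then $w'$ contains at least $k$ letters of weight $1+|\gamma|$, and
each missing syllable is represented by a letter of at most this weight.
Replace $w'$ by the inverse of the missing part.

In either case, if $w'$ has weight $\ell$, the weight of $w$ drops by at least
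$\ell/2$, and by the claim the move costs $f(O(\ell))$. After moves of total
cost $f(O(n))$ we reach a word of weight at most $n$ without $y$--letters. It
represents $v$ in $\Lambda_0$. Retracting $\Lambda_0$ to $G$ shows that $v$ has
length $O(n)$. If $v=1$, the claim completes the bound on cost.
\end{proof}

\section{The ambient group}\label{sec:ambient}

Fix a uniform presentation of a group $\Lambda$. In this section we embed
$\Lambda$ in a finitely presented group $H$ and study cosets in $H$.

\subsection*{The cell structure}
We may assume that every symbol occurs in a scheme and that schemes have length
at least two, by adding cancelling pairs. Replace each occurrence of a symbol
$r$ by a new symbol $r'$ with $\Sigma_{r'}=\Sigma_r$, and add the scheme
$r'(\gamma)r(\gamma)^{-1}$. This preserves weighted lengths, and any bound
$f(O(n))$ on cost.

Let $B$ be the complex with one vertex $o$, a loop for each symbol, and a disk
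for each scheme. We call its $1$--skeleton the \emph{rose}. Each corner of a
disk now joins ends of two different loops, and no two corners join the same
pair of ends. Subdivide each loop into three edges. In a disk with $m$ sides,
draw a concentric $2m$--gon and join its vertices by \emph{radial} edges to the
$2m$ new vertices on the boundary. This cuts the disk into a central face, $m$
squares along the middle edges, and $m$ pentagons at the corners. From now on,
a \emph{cell} of $B$ is a closed cell of this subdivision. The letters $e$ and
$j$ denote edges and faces of $B$.

Let $Z$ be the presentation complex of $\Lambda$, subdivided in the same way
except for the disks of the extra relators. Each of its other cells has a
\emph{type}, which is a cell of $B$, and a \emph{label}. The label lies in
$\Gamma/\Sigma_r$ for a cell inside a loop $r$, and in $\Gamma$ for a cell
inside a disk. The size of a cell is the size of its label; the vertex $o$ has
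size $0$. Let $Z_c$ be the union of the closed cells of type $c$.

For each cell $c\neq o$, a copy $\Gamma_c$ of $\Gamma$ acts on $Z_c$. It acts
by left multiplication on labels, except that if $c$ is not contained in the
rose and meets the $i$-th side of its disk, it acts on the labels there through
$\pi_i$. It is transitive on the cells of each type. For
$o\neq c'\subset c$ there is a length-preserving isomorphism
$\Gamma_c\to\Gamma_{c'}$, namely the identity or $\pi_i$. These isomorphisms
respect the actions and are closed under composition.

Say that $c$ has \emph{level} $0$ if it contains $o$, level $1$ if it meets the
rose but does not contain $o$, and level $2$ otherwise.

\begin{lemma}\label{cells}
\begin{enumerate}
\item If two cells of $B$ meet, their intersection is a cell, whose level is
the larger of their levels.
\item Each component of $Z_c$ is contractible. If $a$ is a vertex of $c$ with
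the same level as $c$, then each component has exactly one vertex of type $a$,
and all its cells of type $c$ contain that vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
A square meets the rose in a middle edge. A pentagon meets it in two edges on
different loops, and no other pentagon contains both. Faces that meet off the
rose are neighbors in one disk and share just one edge. So intersections are
cells. If two cells meet the rose and share a vertex off the rose, then they
share the radial edge at that vertex. This gives the assertion about levels.

If $c$ is a face meeting the rose, collapse each face of $Z_c$ through its edge
on the central polygon. What remains is a forest. It is a single tree rooted at
$o$ if $c$ is a pentagon, and has one tree for each middle edge if $c$ is a
square. If $c$ is a radial edge or an edge at $o$, the components are stars. In
the remaining cases they are single cells. In each case (2) follows.
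\end{proof}

For each $c$, fix a vertex $a$ as in (2). The vertex of type $a$ in a component
of $Z_c$ is its \emph{apex}.

\subsection*{The groups}
Form $Z^+$ by joining a new base point to each vertex of $Z$ by an edge, called
a \emph{hair}. Put $K=\pi_1(Z^+)$. It is the free product of
$\Lambda=\pi_1(Z,o)$ with a free group, and it is presented by the edges and
$2$--cells of $Z$. For an edge or face $c$ define $K_c=\pi_1(Z_c^+)$ in the
same way, and put
\[
M_c=K_c\rtimes\Gamma_c .
\]
For a vertex $z$ of $Z_c$, let $t_z\in K_c$ be given by a path from $z$ to the
apex of its component. Put $t_z=1$ for $z\notin Z_c$. Sending each edge from
$z$ to $z'$ to $t_zt_{z'}^{-1}$ defines a retraction $K\to K_c$. In particular
$K_c\leq K$.

Let $Q$ be the amalgam of $K$ with all the groups $M_j$, each along $K_j$. Let
$\Phi$ be the free product of the groups $\Gamma_j$. Killing $K$ retracts $Q$
onto $\Phi$. Let $\Phi_e\leq\Phi$ be generated by the $\Gamma_j$ with
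$j\supset e$, and let $\iota\colon\Phi_e\to\Gamma_e$ restrict to the given
isomorphism on each factor. Define
\[
D_e=K_e\rtimes\Phi_e\leq Q,\qquad P_e=M_e\times\Phi_e,
\]
and embed $D_e$ in $P_e$ by $k\phi\mapsto(k\iota(\phi),\phi)$. Finally, let $H$
be the amalgam of $Q$ with all the groups $P_e$, each along $D_e$. The
retraction to $\Phi$ extends to $\pi\colon H\to\Phi$, killing each
$M_e=M_e\times1$.

For $j\supset e$ put $N_{ej}=K_e\rtimes\Gamma_j\leq M_j\cap D_e$. We generate
$H$ by the standard generators of all $\Gamma_e$ and $\Gamma_j$, together with
the edges of $Z$ that have trivial label. The groups $M_c$, $N_{ej}$, $D_e$,
$P_e$, and $Q$ are generated by the evident subsets. A \emph{$K$--path} is a
concatenation of $M_j$--paths, for various $j$, each of which represents an
element of its group $K_j$.

\begin{lemma}\label{catzero}
The groups $M_c$ and $P_e$ are CAT(0). Any two points of $\Gamma_j$ are joined
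by a $\Gamma_j$--path that is straight in $M_j$ and in every $P_e$ with
$e\subset j$. The group $H$ is finitely presented.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts geometrically on a product of trees $Y$. Each standard
subgroup acts cocompactly on a convex subset, namely a point or a product of
trees and diagonals. By Lemma \ref{cells}, $K_c$ is free on the $t_z$ with
$z\in Z_c$ not an apex, and $\Gamma_c$ permutes this basis. So $M_c$ is
obtained from $\Gamma_c$ by adding finitely many stable letters, each
centralizing a standard subgroup with its coordinates permuted. By
\cite[II.11.21]{BH}, $M_c$ acts geometrically on a CAT(0) space containing a
convex $\Gamma_c$--invariant copy of $Y$. The free product $\Phi_e$ acts
similarly, with a copy of $Y$ for each factor. In the product space for $P_e$,
the group $\Gamma_j$ preserves the graph of an isometry between two copies of
$Y$, which is a convex rescaled copy of $Y$. So paths following geodesics of
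$Y$ are straight in all these groups.

Let $H'$ have the generators of $H$, and as relators those of finite
presentations of the $M_j$ and $P_e$, together with the extra relators. The
maps $M_j\to H'$ and $P_e\to H'$ agree on the generators of $N_{ej}$, hence on
$K_e$. So each edge of $Z$ has a well-defined image, and we get a homomorphism
$K\to H'$. It extends to $Q$, and agrees with $P_e\to H'$ on the generators of
$D_e$. Hence it extends to an inverse of $H'\to H$.
\end{proof}

\begin{lemma}\label{undistorted}
The subgroups $\Gamma_j$, $M_c$, $N_{ej}$, $D_e$, $P_e$, and $Q$ are
undistorted in $H$. Any two points of a coset of $K$ are joined by a short
$K$--path.
\end{lemma}

\begin{proof}
We extend $K\to K_c$ to a retraction $\theta_c\colon H\to M_c$. If $c\cap c'$
is a cell other than $o$, map $\Gamma_{c'}$ to $\Gamma_c$ by the isomorphisms
$\Gamma_{c'}\to\Gamma_{c\cap c'}\leftarrow\Gamma_c$. These respect the actions
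on $Z_{c\cap c'}$, so we get a homomorphism on $M_{c'}$. Otherwise $K_{c'}$ is
killed, because $t_o=1$, and we kill $M_{c'}$. This defines $\theta_c$ on $Q$
and on each $M_e$. On the factor $1\times\Phi_e$ of $P_e$, use the trivial map
if $c\cap e$ is a cell other than $o$, and the map
$(1,\phi)\mapsto\theta_c(\phi)$ otherwise. In both cases one factor of $P_e$ is
killed, and the definitions agree on $D_e$.

Thus $M_c$ is a retract of $H$, and so is $\Gamma_j$. Combining $\theta_e$ with
$H\to\Phi\to\Phi_e$ gives a retraction onto $P_e$. Also $\theta_e$ maps
$N_{ej}$ isomorphically to $M_e$, so $N_{ej}$ is undistorted. If
$k\phi\in D_e$ has length $n$ in $H$, then $\phi=\pi(k\phi)$ has length $O(n)$
in $\Phi_e$, and so $k$ has length $O(n)$ in $N_{ej}$. Hence $D_e$ is
undistorted.

Take a geodesic between two points of $Q$. Each excursion from $Q$ begins and
ends in one coset of some $D_e$, by the structure of the amalgam, and can be
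replaced by a short $D_e$--path. Likewise, each excursion from $K$ of a
$Q$--path can be replaced by a short $M_j$--path with ends in a coset of $K_j$.
\end{proof}

\subsection*{The hair tree}
The universal cover of $Z^+$ contains copies of the universal cover of $Z$,
which we call \emph{sheets}. Collapsing each sheet to a vertex gives a tree
$T$. Its other vertices are the elements of $K$, which we call \emph{points}.
Its edges are the hairs, each with the type and size of the vertex of $Z$ at
its end. Each coset of $K$ in $H$ carries a translate of $T$. We write $[x,y]$
for geodesics in $T$, while $d$ is always the metric of $H$.

A coset $W$ of $K_c$ determines a component of the preimage of $Z_c^+$.
Collapsing the lifted components of $Z_c$ in it gives a connected graph that
immerses, and hence embeds, in $T$. Call its image $T_W$. The points of $T_W$
are the elements of $W$. The hairs of $T_W$ at one of its sheets end at the
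vertices of a single lifted component of $Z_c$.

An edge of $Z$ of type $e$ is a conjugate of the generator of type $e$ by some
$\gamma\in\Gamma_j$, for any $j\supset e$. Fix such a word for each edge, with
$\gamma$ shortest. An edge path in a sheet, between the ends of two hairs, then
gives a $K$--path between their points. We call it a \emph{sheet path}. An edge
of size $n$ contributes $2n+1$ to its length.

\begin{lemma}\label{hairs}
Let $x$ and $y$ be distinct points of $T$.
\begin{enumerate}
\item Every point of $[x,y]$ is within $O(d(x,y))$ of $x$, and every hair of
$[x,y]$ has size $O(d(x,y))$.
\item If $x,y$ lie in one coset of $K_c$ and are joined to a sheet by hairs of
size at most $n$, then they are joined by a sheet path over $Z_c$ of length
$O(n+1)$.
\item If $x,y$ are adjacent to one sheet, they are joined by a short sheet
path.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an $M_j$--path of length $n$ from $x$ to a point of $xK_j$. Replace
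each vertex $h$ by the point $h\,\pi(x^{-1}h)^{-1}$ of $xK_j$, which is within
$2n$ of $x$. Consecutive points are equal, or differ by an edge of $Z$ of size
at most $n$. So they span a path in $T$ whose hairs have size at most $n$.
Doing this for each piece of a short $K$--path from $x$ to $y$ gives a path in
$T$ that contains $[x,y]$. This proves (1).

A vertex of $Z_c$ of size at most $n$ lies in a cell of type $c$, all of whose
vertices and edges have size at most $n$. This cell contains the apex, which
gives (2).

For (3), take a short $K$--path with break points $x=x_0,\dots,x_m=y$. Each
$[x_{i-1},x_i]$ passes through the given sheet at most once. By (1) and (2),
such a passage can be made by a sheet path of length $O(d(x_{i-1},x_i))$. Since
$T$ is a tree, each passage enters the sheet by the hair through which the
previous one left. So these sheet paths concatenate to one from $x$ to $y$.
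\end{proof}

\subsection*{Gates}
Let $W,W'$ be cosets of $K_c,K_{c'}$ in one coset of $K$. We define a set
$\Pi(W,W')\subset W$, the \emph{gate}. If $W\cap W'$ is non-empty, the gate is
$W\cap W'$. Otherwise let $\tau$ be the vertex of $T_W$ nearest to $T_{W'}$. If
$\tau$ is a point, it is the gate. If $\tau$ is a sheet, the gate is the point
whose hair ends at the apex of the lifted component of $Z_c$ belonging to
$T_W$.

\begin{lemma}\label{gateK}
\begin{enumerate}
\item If $W\cap W'$ has more than one point, then $c\cap c'$ is an edge or a
face, and $W\cap W'$ is a coset of $K_{c\cap c'}$.
\item If $x\in W$ and $x'\in W'$, then $d(x,\Pi(W,W'))=O(d(x,x'))$.
\item If $c,c'\subset j$ and $W,W'$ lie in one coset of $K_j$, then
$\Pi(W\gamma,W'\gamma)=\Pi(W,W')\gamma$ for all $\gamma\in\Gamma_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $T_W$ and $T_{W'}$ share a hair. Let $C,C'$ be the lifted components of
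$Z_c,Z_{c'}$ containing its end. By Lemma \ref{cells}, $c\cap c'$ is a cell
with the same level as one of $c,c'$, say $c$. Choose a vertex $a$ of
$c\cap c'$ of that level. The set $C\cap C'$ is a union of lifted components of
$Z_{c\cap c'}$. Each has a vertex of type $a$, and $C$ has only one. So
$C\cap C'$ is connected and contains this vertex, whose size is at most that of
any vertex of $C$. Applying connectedness at each sheet between two points of
$W\cap W'$ proves (1).

For (2), the geodesic $[x,x']$ meets $T_W\cap T_{W'}$ if this is non-empty, and
passes through $\tau$ otherwise. If it contains a point of the gate, use Lemma
\ref{hairs}(1). If not, it passes through a sheet adjacent to a point of the
gate. Let $h,h'$ be the hairs by which it enters and leaves. They have size
$O(d(x,x'))$, and their points are within $O(d(x,x'))$ of $x$. If
$W\cap W'=\emptyset$, the sheet is $\tau$, the hair $h$ lies in $T_W$, and the
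apex hair is no larger than $h$. If $W\cap W'\neq\emptyset$, take the sheet in
$T_W\cap T_{W'}$. Then $h$ lies in $T_W$ and $h'$ in $T_{W'}$, and the first
paragraph provides a common hair no larger than one of them. In both cases
Lemma \ref{hairs}(2) finishes the proof.

Conjugation by $\gamma$ on $K_j$ is induced by a type-preserving automorphism
of $Z_j^+$. So right multiplication by $\gamma$ extends to a type-preserving
isomorphism $T_{xK_j}\to T_{x\gamma K_j}$. The definition of the gate uses
types but not sizes, so (3) follows.
\end{proof}

Let $T_Q$ be the Bass--Serre tree of $Q$. Its vertices are the cosets of $K$
and of the $M_j$, and its edges are the cosets of the $K_j$. A $Q$--path
between points of two vertex cosets meets every edge coset between them, in
order.

\begin{lemma}\label{gateQ}
Let $U,U'$ be distinct cosets of $D_e,D_{e'}$ in $Q$. There is a coset
$Y\subset U$ of some $\Gamma_j$, with $j\supset e$, such that
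$d(x,Y)=O(d(x,x'))$ for all $x\in U$ and $x'\in U'$.
\end{lemma}

\begin{proof}
The edges $uK_j$, for $u\in U$ and $j\supset e$, form a subtree $S_U$ of $T_Q$.
It contains every edge at each of its $M_j$--vertices, since
$M_j=\Gamma_jK_j$. The map $\pi$ is constant on each coset $\lambda$ of $K$,
and its fibers in $U$ are cosets of $K_e$. So for $\lambda\in S_U$ the set
$W_\lambda=U\cap\lambda$ is a coset of $K_e$, and the edges of $S_U$ at
$\lambda$ are the cosets $W_\lambda K_j$ with $j\supset e$. If $x\in U$ and
$x_1\in\lambda$, then $x\,\pi(x^{-1}x_1)\in W_\lambda$. Hence
\begin{equation}\label{slide}
d(x,W_\lambda)=O(d(x,\lambda)).
\end{equation}
Define $S_{U'}$ and $W'_\lambda$ likewise, and join $x$ to $x'$ by a short
$Q$--path $p$.

Suppose $S_U$ and $S_{U'}$ are disjoint. The geodesic between them leaves $S_U$
at a coset $\lambda$ of $K$, along an edge $W'$. As $W'$ is not in $S_U$, Lemma
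\ref{gateK}(1) shows that $\Pi(W_\lambda,W')$ is a single point. The path $p$
meets $W'$. By \eqref{slide} and Lemma \ref{gateK}(2), this point is within
$O(d(x,x'))$ of $x$. Take for $Y$ any coset of the required kind through it.

Otherwise $p$ meets some coset $\lambda$ of $K$ in $S_U\cap S_{U'}$. Since
$U\neq U'$, the gate $w_\lambda=\Pi(W_\lambda,W'_\lambda)$ is a single point.
By \eqref{slide}, for both $x$ and $x'$, it is within $O(d(x,x'))$ of $x$. It
remains to place all the points $w_\lambda$ in one coset $Y$.

The two subtrees cannot share two edges at a coset $\lambda$ of $K$. These
would be cosets of $K_j$ and $K_{j'}$ with $j\neq j'$ and
$e,e'\subset j\cap j'$. Then $e=e'$, and Lemma \ref{gateK}(1) would give
$W_\lambda=W'_\lambda$ and $U=U'$. So $S_U\cap S_{U'}$ is a single coset of
$K$, or the star of a coset of some $M_j$. In the second case the points
$w_\lambda$ form a coset of $\Gamma_j$, by Lemma \ref{gateK}(3).
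\end{proof}

\section{Filling disks in the ambient group}\label{sec:filling}

We can now state the embedding theorem and draw its consequences. Its proof
occupies the remainder of the section.

\begin{theorem}\label{main}
Let $G=\langle X\mid R\rangle$ with $X$ finite and $R$ splittable. Suppose that
null words of length $n$ have mass at most $f(n)$, where $f(n)/n^2\geq1$ is
non-decreasing. Then $G$ is an undistorted subgroup of a finitely presented
group with Dehn function $\preceq f$.
\end{theorem}

The group will be $H$, which contains $\Z^2$ and so is not hyperbolic. If $f$
is quadratic, its Dehn function is therefore exactly quadratic.

\begin{theorem}\label{expanders}
There is a finitely presented group with quadratic Dehn function whose Cayley
graph contains a sequence of expanders, embedded with uniform bi-Lipschitz
constants. This group has no coarse embedding in Hilbert space, is not exact,
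and does not satisfy the Baum--Connes conjecture with coefficients.
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} to the presentation in Lemma \ref{monster}. Expanders
do not embed coarsely in Hilbert space \cite{Gromov2}, whereas exact groups do
\cite{Ozawa,Yu}. A finitely generated group in which expanders embed coarsely
fails the Baum--Connes conjecture with coefficients \cite{HLS}.
\end{proof}

\begin{corollary}\label{time}
If the word problem of a finitely generated group $G$ is solvable in
nondeterministic time $T$, where $T(n)\geq n$ is superadditive, then $G$ is an
undistorted subgroup of a finitely presented group with Dehn function
$\preceq T(n)^2$.
\end{corollary}

\begin{proof}
Fix a generator $x$. Let $R$ consist of the unreduced words $w(xx^{-1})^t$ such
that the machine accepts $w$ within $t$ steps. This language is in
nondeterministic linear time, and null words of length $n$ have mass at most
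$9T(n)^2$. Take $f(n)=9n^2\max_{1\leq m\leq\lceil n\rceil}(T(m)/m)^2$.
Superadditivity gives $T(m)/m\leq2T(n)/n$ for integers $m\leq n$, so
$f\preceq T^2$.
\end{proof}

\begin{corollary}\label{examples}
The first Grigorchuk group, and each finitely generated subgroup of
$\GL_k(\Q)$, is an undistorted subgroup of a group with quadratic Dehn
function.
\end{corollary}

\begin{proof}
It suffices that the set of all null words be splittable. Grigorchuk's
algorithm \cite{Grigorchuk}, in linear time, either rejects a word $w$ or
produces two words of length at most $(|w|+1)/2$ which are both null if and
only if $w$ is. Take $a=2$ and $b=3/2$. For rational matrices, clear
denominators and use Lemma \ref{arithmetic}.
\end{proof}

From now on, assume that null words of weight $n$ in the uniform presentation
of $\Lambda$ have cost $f(O(n))$. We fill loops in $K$, then in $Q$, and then
in $H$. All areas are measured in $H$.

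\subsection*{Loops in $K$}
An edge path in $Z$ can be pushed into the $1$--skeleton of the original
presentation complex. Push each edge of a central polygon across the adjacent
square or pentagon, which has the same label, and then remove backtracking. A
closed sheet path of length $n$ becomes a word of weight $O(n)$ in this way,
after a change of base point if it is not based at $o$.

\begin{lemma}\label{sheets}
A closed sheet path of length $n$ has area $f(O(n))$.
\end{lemma}

\begin{proof}
Consider the boundary of a face of $Z$ of type $j$ and label $\gamma$. The word
for each of its edges can be replaced by a short $N_{ej}$--path, working in
$P_e$. The result is a loop in $M_j$. Since these groups are CAT(0), the area
is $O((1+|\gamma|)^2)$. So pushing the path uses area $O(n^2)$, and each
relator of $\Lambda$ has area at most a constant times its cost.
\end{proof}

\begin{lemma}\label{loopsK}
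A closed $K$--path of length $n$ has area $f(O(n))$.
\end{lemma}

\begin{proof}
Call a $K$--path from $x$ to $y$ \emph{monotone} if it is a concatenation of
\emph{steps} whose break points lie in order on $[x,y]$, each step being a
sheet path or an $M_j$--path with ends in a coset of $K_j$. Every $K$--path is
a concatenation of monotone paths. We verify the hypotheses of Lemma
\ref{gromov}.

To find a short monotone path, take a short $K$--path with break points
$x=x_0,\dots,x_m=y$ and pieces of lengths $n_i$. Suppose we have reached a
point $z\neq y$ of $[x,y]$. Let $i$ be the last index with
$z\in[x_{i-1},x_i]$, and let $z'$ be the last point of $[x,y]$ in this segment.
By Lemma \ref{hairs}(1) there is an $M_j$--step from $z$ to $z'$ of length
$O(n_i)$. If $z'\neq y$, let $z''$ be the next point of $[x,y]$. Every path in
$T$ from $x_i$ to $y$ contains $z''$, so the last index $i'$ for $z''$ exceeds
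$i$. By Lemma \ref{hairs} there is a sheet path from $z'$ to $z''$ of length
$O(n_i+\dots+n_{i'})$. Continue from $z''$. The total length is $O(\sum n_i)$.

Now take a triangle of monotone paths, of total length $n$. Closed steps can be
filled and discarded. The corners span a tripod in $T$. Orient its legs toward
the center. On each leg, mark its last point and the break points of the two
sides that run along it. An interval $[z,z']$ between consecutive marked points
lies in a step of each of these sides, and $d(z,z')$ is at most a constant
times the length of either step, by Lemma \ref{hairs}(1). Unless $z'$ is the
last point of the leg, one of these two steps ends at $z'$. Charging the
interval to that step gives $\sum d(z,z')=O(n)$.

Replace each $M_j$--step by short $M_j$--paths between the successive marked
points on its segment. This uses area $O(n^2)$, and the total length remains
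$O(n)$. The loop now consists of a bigon over each interval, together with a
triangle at the center if the center is a sheet. It suffices to fill each of
these, of length $\ell$ say, with area $f(O(\ell))$.

Suppose a bigon has an $M_j$--side and an $M_{j'}$--side. If $j=j'$, fill it in
$M_j$. Otherwise its ends lie in a coset of $K_e$, where $e=j\cap j'$, by Lemma
\ref{gateK}(1). Replace the sides by short $N_{ej}$-- and $N_{ej'}$--paths and
fill in $P_e$. In all other cases the corners are adjacent to one sheet. By
Lemma \ref{hairs}(1) and (2), each $M_j$--side can be replaced by a short sheet
path over $Z_j$. This uses quadratic area, as in the proof of Lemma
\ref{sheets}. That lemma then fills the loop.
\end{proof}

\subsection*{Ladders}
Let $A$ be $Q$ or $H$. It is an amalgam of a \emph{central} group ($K$ or $Q$)
with \emph{outer} groups (the $M_j$ or the $P_e$). We use these words also for
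paths, and for vertices of the Bass--Serre tree. Two points of an edge coset
are joined by a short path that is both central and outer, namely an
$M_j$--path or a $D_e$--path. Call it a \emph{plain rung}.

A \emph{crossing} consists of two distinct edges $E,E'$ at a central vertex,
points $x,y\in E$ and $x',y'\in E'$, and central paths from $x$ to $x'$ and
from $y$ to $y'$. Its \emph{width} is one more than the total length of these
paths.

\begin{lemma}\label{ladders}
Suppose closed central paths of length $n$ have area $f(O(n))$. Suppose that
for each crossing we can choose paths from $x$ to $y$ and from $x'$ to $y'$,
called \emph{rungs}, with the following properties whenever all widths,
lengths, and distances concerned are $O(n)$.
\begin{enumerate}
\item[(a)] A rung and a plain rung with the same ends bound area $O(n^2)$.
\item[(b)] The rungs and central paths of a crossing of width $\ell$ bound area
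$f(O(\ell))+O(\ell n)$.
\item[(c)] If rungs of crossings of widths $\ell,\ell'$ lie on different edges
at an outer vertex, and their ends are joined by outer paths of total length
$\ell''$, the resulting quadrilateral has area $O((\ell+\ell'+\ell'')n)$.
\end{enumerate}
Then closed $A$--paths of length $n$ have area $f(O(n))$.
\end{lemma}

\begin{proof}
Given $x,y\in A$, consider the geodesic in the tree between their central
vertices. Call a path from $x$ to $y$ \emph{reduced} if it is a concatenation
of one central or outer path for each vertex of this geodesic, with break
points in the successive edge cosets. Every generator gives a reduced path. A
short $A$--path from $x$ to $y$ meets these edge cosets in order, so Lemma
\ref{undistorted} provides a short reduced path. By Lemma \ref{gromov} it is
enough to fill a triangle of reduced paths, of total length $n$.

The triangle spans a tripod, each edge of which is crossed by two sides. Call a
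vertex of the tripod \emph{ordinary} if it is neither the center nor one of the
three corner vertices. At an ordinary vertex $\tau$, let $\ell_\tau$ be one
more than the total length of the two pieces there. The pieces at outer
vertices are not constant, because distinct cosets of an edge group are
disjoint. So $\sum\ell_\tau=O(n)$.

Each ordinary central vertex carries a crossing, and we insert its two rungs.
On the remaining edges insert plain rungs. This cuts the triangle into one loop
for each vertex. There are boundedly many loops at vertices that are not
ordinary or are adjacent to such a vertex. By (a), each of these has area
$f(O(n))$. By (b) and (c), the others have total area at most
$\sum\bigl(f(O(\ell_\tau))+O(\ell_\tau n)\bigr)=f(O(n))$.
\end{proof}

\begin{lemma}\label{loopsQ}
A closed $Q$--path of length $n$ has area $f(O(n))$.
\end{lemma}

\begin{proof}
Consider a crossing of width $\ell$, so that $E,E'$ are cosets of
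$K_j,K_{j'}$. If they share at most one point, then $d(x,y)$ and $d(x',y')$ are
$O(\ell)$ by Lemma \ref{gateK}(2). Use plain rungs, and say that their
\emph{cores} are the constant paths at $x$ and $x'$. Otherwise $E\cap E'$ is a
coset of $K_e$, where $e=j\cap j'$. It contains points $\bar x,\bar y$ within
$O(\ell)$ of $x,y$ respectively. Let the core be a straight $P_e$--path from
$\bar x$ to $\bar y$. Form the two rungs by joining this one core to $x,y$ by
short $M_j$--paths, and to $x',y'$ by short $M_{j'}$--paths.

A core can be replaced by a short $N_{ej}$--path with quadratic area in $P_e$,
which gives (a). In (b) the cores cancel. What remains is at most two closed
$K$--paths of length $O(\ell)$, and Lemma \ref{loopsK} applies.

In (c), put $L=\ell+\ell'+\ell''$. The quadrilateral consists of two cores and
two $M_j$--paths of length $O(L)$. If one core has length $O(L)$, then so does
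the other, and the area is $O(L^2)$ by the argument for (a). So assume that
neither core is constant. Their ends lie in cosets $W,W'$ of $K_e,K_{e'}$,
inside one coset of $M_j$. Choose $\gamma\in\Gamma_j$ so that $W$ and
$W'\gamma$ lie in one coset of $K_j$. Applying $\pi$ shows that
$|\gamma|=O(L)$. If $W$ and $W'\gamma$ share at most one point, Lemma
\ref{gateK}(2) shows that the first core has length $O(L)$. Otherwise $e=e'$
and $W=W'\gamma$, so the ends of both cores lie in one coset of $N_{ej}$.
Replace the two $M_j$--paths by short $N_{ej}$--paths, using area $O(L^2)$.
Lemma \ref{thin}, applied in $P_e$, now gives area $O(Ln)$.
\end{proof}

\begin{lemma}\label{loopsH}
Every loop of length $n$ in $H$ has area $f(O(n))$.
\end{lemma}

\begin{proof}
Consider a crossing of width $\ell$, so that $E,E'$ are cosets of
$D_e,D_{e'}$. By Lemma \ref{gateQ} there are points $\bar x,\bar y$, within
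$O(\ell)$ of $x,y$ respectively, in one coset $Y\subset E$ of some $\Gamma_j$.
Join them by a straight $\Gamma_j$--path as in Lemma \ref{catzero}, again
called the core. Complete it to a rung with short $D_e$--paths. Do the same in
$E'$, with a coset $Y'$ of some $\Gamma_{j'}$.

Rungs are $P_e$--paths of length $O(n)$, which gives (a). Lemma \ref{thin} in
$P_e$ gives (c). The loop in (b) consists of the two cores and two $Q$--paths
of length $O(\ell)$. Suppose $YM_j$ and $Y'M_{j'}$ are the same vertex of
$T_Q$. By Lemma \ref{loopsQ}, we can replace the $Q$--paths by short
$M_j$--paths using area $f(O(\ell))$. Then apply Lemma \ref{thin} in $M_j$.

If they are different vertices, both $Q$--paths meet the first edge coset
between them. The map $\pi$ is constant on this coset, so
$\bar x^{-1}\bar y=\pi(\bar x^{-1}\bar y)$ has length $O(\ell)$. The whole loop
then has length $O(\ell)$, and Lemma \ref{loopsQ} fills it.
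\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{main}}]
Embed $G$ in $\Lambda$ by the Encoding Lemma, and construct $H$ from $\Lambda$.
Then $G\leq\Lambda\leq K\leq Q\leq H$. The group $H$ is finitely presented by
Lemma \ref{catzero}, and has Dehn function $\preceq f$ by Lemma \ref{loopsH}.

Let $g\in G$ be non-trivial. In the hair tree, the points $1$ and $g$ are
joined to one sheet by hairs of type $o$. By Lemma \ref{hairs}(3) there is a
sheet path between them of length $O(d(1,g))$. Pushing it gives a word of
weight $O(d(1,g))$ that represents $g$ in $\Lambda$. By the Encoding Lemma, $g$
has length $O(d(1,g))$ in $G$. So $G$ is undistorted.
\end{proof}

\end{document}
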